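# Stratification and the tensor product property for small quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the representation category of the small quantum group is stratified by cohomology, for every semisimple group and every root of unity. Thus support satisfies the tensor product property, classifies thick and localizing tensor ideals, and computes the Balmer spectrum. The same method stratifies Drinfeld doubles of Frobenius kernels of simply connected semisimple groups in every characteristic. The main ingredient is a homological substitute for the quasi-logarithms used by Friedlander and Negron.

## 1. Introduction

Let $\mathcal C$ be a finite tensor category over an algebraically closed field $k$, and put $H=\operatorname{Ext}^{2*}_{\mathcal C}(\mathbf 1,\mathbf 1)$. Support theory asks whether the *tensor product property*
$$\operatorname{supp}(M\otimes N)=\operatorname{supp}M\cap\operatorname{supp}N$$
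holds in $\operatorname{Proj}H$, and whether support classifies tensor ideals.

### Previous results

For finite group schemes both answers are positive, by Friedlander–Pevtsova [FP] and Benson–Iyengar–Krause–Pevtsova [BIKP]. For braided, non-symmetric categories and their Borel parts, the closest results are these.

- Friedlander and Negron [FN] treat the Drinfeld double of a Frobenius kernel in a smooth group admitting a quasi-logarithm. They classify thick ideals, and prove the tensor product property when one factor is finite-dimensional.
- Boe, Kujawa and Nakano [BKN] treat modules over Lusztig's *big* quantum group, at orders above the Coxeter number $h$. They record the tensor product property for the small quantum group as open.
- Small quantum Borel algebras are treated by Negron–Pevtsova [NP1] in type $A$, and by Nakano–Vashaw–Yakimov [NVY] in all types at large odd order.
- For the small quantum group itself, Negron and Pevtsova [NP2] compute the Balmer spectrum for $SL_2$. In type $A$ they construct a surjection onto it from the projectivized Springer resolution. At large odd order they expect it always to be the projectivized nilpotent cone.
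- Coulembier [Co] proves that support is compatible with restriction to Levi subalgebras, for modules that lift to the big quantum group. This is expected for all modules.

### New results

Let $G$ be a complex semisimple group with root, character and weight lattices $\mathsf Q\subset\mathsf X\subset\mathsf P$. A *root of unity* is a form $q=\exp(\pi i\kappa)$, where $\kappa$ is a rational, symmetric, Weyl-invariant form on $\mathsf P$. Let $\operatorname{rep}G_q$ be the braided category of finite-dimensional $\mathsf X$-weight modules over Lusztig's divided power algebra.

By Negron [N1], the maximal Tannakian subcategory of its Müger center is $\mathcal E\simeq\operatorname{rep}\check G$ for a semisimple group $\check G$, and the de-equivariantization
$$\mathcal C(G,q)=\operatorname{Vec}\otimes_{\mathcal E}\operatorname{rep}G_q$$
is a braided finite tensor category. This is the representation category of the small quantum group.

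If $G$ is adjoint, and the order $\ell$ is odd and prime to the lacing number and to the determinant of the Cartan matrix, it is the category of modules over Lusztig's Hopf algebra $u_\zeta(\mathfrak g)$. Even orders give the modular categories studied in logarithmic conformal field theory.

**Theorem A.** *For every $G$ and $q$, the category $\mathcal C=\mathcal C(G,q)$ is stratified in the sense of §2. In particular:*

1. *The tensor product property holds for all modules, including infinite-dimensional ones.*
2. *Localizing tensor ideals of the big stable category correspond to subsets of $\operatorname{Proj}H$.*
3. *Thick tensor ideals of the stable category correspond to specialization closed subsets of $\operatorname{Proj}H$, and its Balmer spectrum is $\operatorname{Proj}H$.*
4. *Let $f:\mathcal C\to\mathcal D$ be a tensor functor to a finite tensor category with finitely generated cohomology. For $V\in\mathcal C$, the support of $f(V)$ is the preimage of the support of $V$.*

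For $u_\zeta(\mathfrak g)$ with $\ell>h$, the ring $H$ is the coordinate ring of the nilpotent cone $\mathcal N$ [GK]. So the Balmer spectrum is $\mathbb P(\mathcal N)$ in every Dynkin type. Part (4) gives compatibility with restriction to every Hopf subalgebra, with no lifting hypothesis.

**Theorem B.** *Let $\operatorname{char}k=p>0$. Let $\mathbb G$ be either a simply connected semisimple group, with $p$ arbitrary, or a smooth affine group admitting a quasi-logarithm. For every $r$, the category of modules over the Drinfeld double $D(\mathbb G_{(r)})$ is stratified. Hence (1)–(4) hold for it.*

This strengthens the main theorems of [FN], and removes the restriction on $p$ for simply connected groups. We do not treat doubles of arbitrary finite group schemes.

Both theorems rest on the following result, whose terms are defined in §4.

**Theorem C.** *Let $G$ be simply connected semisimple, over any field and with any quantum parameter. The trivial Yetter–Drinfeld module over $\mathcal O_q(G)$ lies in the thick subcategory of the bounded derived category generated by free Yetter–Drinfeld modules.*

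At $q=1$ this says that the skyscraper sheaf at the identity is finitely built, conjugation-equivariantly, from the sheaves $V\otimes\mathcal O_G$. A quasi-logarithm gives this near the identity, by a Koszul complex.

The case $q=1$ of Theorem C is due to Fargues and Scholze [FS, §VIII.5], whose reduction to a Borel subgroup we follow. Bichon [Bi] introduced free Yetter–Drinfeld resolutions and constructed one for quantum $SL_2$. Our Demazure argument is modeled on Steinberg's basis [St]; compare [SvdK]. Section 3 adapts the Koszul complex technique of [ABIM, BIK2], and the use of a smooth central deformation follows [NP1].

## 2. A criterion for stratification

### Conventions

Let $\mathcal T=\mathcal T(\mathcal C)$ be the homotopy category of complexes of injectives in $\operatorname{Ind}\mathcal C$; see [BK]. It is monoidal and compactly generated. Its compact objects are rigid and form $D^b(\mathcal C)$. Injective resolutions embed $D^b(\operatorname{Ind}\mathcal C)$ in $\mathcal T$, and the acyclic complexes form the big stable category.

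A tensor functor $f$ induces a monoidal functor $f^*$. Its right adjoint $f_*$ preserves coproducts and satisfies the projection formula. We write $H^*(M)=\operatorname{Hom}^*(\mathbf 1,M)$, and $\langle M\rangle$ for the localizing tensor ideal generated by $M$.

Assume that $\mathcal C$ is braided. Let $R\to H$ be a map from a commutative graded algebra with finitely many generators, all of positive even degree. For a sequence $\mathbf x$ of homogeneous elements, the Koszul object $M/\!/\mathbf x=M\otimes(\mathbf 1/\!/\mathbf x)$ is the iterated cone of the $x_i$. Each $x_i$ acts nilpotently on it, and $\mathbf 1/\!/\mathbf x$ is self-dual up to shift. For an ideal, we use a sequence of generators.

We use the local cohomology of [BIK1] and [BIK2, §3], whose formal arguments need only a braiding. For a homogeneous prime $\mathfrak p\subset R$, the functor $\Gamma_{\mathfrak p}=\Gamma_{\mathfrak p}\mathbf 1\otimes-$ projects onto the objects $M$ such that $\operatorname{Hom}^*(V,M)$ is $\mathfrak p$-local and $\mathfrak p$-torsion for all compact $V$. The objects $\Gamma_{\mathfrak p}M$ together generate $\langle M\rangle$. For $R=H$, the support is $\operatorname{supp}M=\{\mathfrak p:\Gamma_{\mathfrak p}M\ne0\}$. On compact objects this is the usual cohomological support.

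We call $\mathcal C$ **stratified** if:

- $H$ is finitely generated, and $H^*(V)$ is finite over $H$ for every compact $V$;
- for every homogeneous prime $\mathfrak p\subset H$, every nonzero $M\in\Gamma_{\mathfrak p}\mathcal T$ satisfies $\langle M\rangle=\Gamma_{\mathfrak p}\mathcal T$.

This implies (1)–(4), as follows. A localizing ideal is generated by the objects $\Gamma_{\mathfrak p}\mathbf 1$ that it contains. Passing to the stable category discards the irrelevant prime, which gives (2). If $\Gamma_{\mathfrak p}M$ and $\Gamma_{\mathfrak p}N$ are nonzero, each generates $\Gamma_{\mathfrak p}\mathbf 1$, so their product is nonzero. This gives (1).

For compact $V,V'$ with $\operatorname{supp}V\subset\operatorname{supp}V'$ we have $V\in\langle V'\rangle$. By compactness, $V$ lies in the thick ideal generated by $V'$. Koszul objects realize all closed sets, so (3) follows using [Ba, Theorem 5.2]. Finally, $V$ generates the same thick ideal as some $\mathbf 1/\!/\mathbf x$. Thus $f(V)$ generates the same one-sided thick ideal as $\mathbf 1/\!/f(\mathbf x)$, which gives (4).

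### The criterion

The braiding makes the tensor product $m:\mathcal C\boxtimes\mathcal C\to\mathcal C$ a tensor functor. Let $p_1,p_2:\mathcal C\to\mathcal C\boxtimes\mathcal C$ be the two inclusions, so that $mp_i=\mathrm{id}$. Since $m$ preserves projectives, its right adjoint is exact, and $\Delta=m_*\mathbf 1$ is compact.

Let $x_1,\dots,x_n$ generate $R$. Put $\delta(x)=x\otimes1-1\otimes x$ and $\boldsymbol\delta=(\delta(x_1),\dots,\delta(x_n))$.

**Proposition 2.1.** *The category $\mathcal C$ is stratified if the following condition holds.*

$(*)$ *If $N\in\mathcal T(\mathcal C\boxtimes\mathcal C)$ has $m^*N=0$ and every $\delta(x_i)$ acts nilpotently on $N$, then $N=0$.*

*Proof.* Fix a homogeneous prime $\mathfrak p\subset R$ and nonzero objects $M,Y\in\Gamma_{\mathfrak p}\mathcal T$. Suppose that $\operatorname{Hom}^*(V\otimes M,Y)=0$ for all compact $V$. Steps 1 and 2 derive a contradiction.

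Put $K=\mathbf 1/\!/\mathfrak p$. After tensoring $M$ and $Y$ with suitable compact objects, we may assume that
$$M'=H^*(K\otimes M),\qquad Y'=\operatorname{Hom}^*(K,Y)$$
are nonzero. They are modules over the graded artinian local ring $\bar R=R_{\mathfrak p}/\mathfrak p^aR_{\mathfrak p}$ for some $a$.

*Step 1.* On $\mathcal T(\mathcal C\boxtimes\mathcal C)$ define
$$e(N)=p_{1*}(N\otimes p_2^*M),\qquad h(N)=\operatorname{Hom}^*(e(N),Y).$$
By Brown representability, $h=\operatorname{Hom}^*(-,U)$ for some $U$. For compact $C$, the projection formula gives $e(C\otimes\Delta)\cong m^*C\otimes M$. Hence $h(C\otimes\Delta)=0$ for all compact $C$, and so $U\otimes\Delta^*=0$.

Since $\Delta$ is a retract of $\Delta\otimes\Delta^*\otimes\Delta$, we get $U\otimes\Delta=0$. Therefore $m^*U=p_{1*}(U\otimes\Delta)=0$. Condition $(*)$ now gives $U/\!/\boldsymbol\delta=0$. Thus
$$h(N/\!/\boldsymbol\delta)=0\quad\text{for every }N.\tag{2.1}$$

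*Step 2.* The Künneth formula gives $p_{1*}p_2^*X\cong\mathbf 1\otimes_kH^*(X)$, first for compact $X$ and then for all $X$. So, as $R\otimes R$-modules,
$$h(K\boxtimes K)\cong\operatorname{Hom}^*_k(M',Y').$$

Choose homogeneous $t_1,\dots,t_d\in R$ giving a Noether normalization of $R/\mathfrak p$. Let $F_i\subset\bar R$ be the graded field of fractions of $k[t_1,\dots,t_i]$. On $\operatorname{Hom}^*_{F_{i-1}}(M',Y')$ the element $\delta(t_i)$ has kernel $\operatorname{Hom}^*_{F_i}(M',Y')$. Its cokernel is $\operatorname{Ext}^1_{F_{i-1}[t_i]}(M',Y')$, which vanishes because $Y'$ is an $F_i$-module. Hence, for
$$N_0=(K\boxtimes K)/\!/(\delta(t_1),\dots,\delta(t_d)),$$
we have $h(N_0)\cong\operatorname{Hom}^*_{F_d}(M',Y')$ up to shift. This is a module over the graded artinian ring $\bar R\otimes_{F_d}\bar R$.

Let $\mathfrak P\subset R\otimes R$ be the preimage of $\mathfrak p$ under multiplication. Then $h(N_0)_{\mathfrak P}$ is killed by a power of $\mathfrak P$. It is nonzero, because it contains $\operatorname{Hom}^*_{\bar R}(M',Y')\ne0$.

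By the long exact sequence, these two properties pass from $h(N)_{\mathfrak P}$ to $h(N/\!/z)_{\mathfrak P}$ for homogeneous $z\in\mathfrak P$. All the $\delta(x_i)$ lie in $\mathfrak P$, so $h(N_0/\!/\boldsymbol\delta)\ne0$. This contradicts (2.1).

*Step 3.* For nonzero $M\in\Gamma_{\mathfrak p}\mathcal T$, we have shown that the right orthogonal of $\langle M\rangle$ in $\Gamma_{\mathfrak p}\mathcal T$ is zero. Bousfield localization gives $\langle M\rangle=\Gamma_{\mathfrak p}\mathcal T$.

Apply this with $\mathfrak p=R_{>0}$ and $M$ projective. The compact object $\mathbf 1/\!/\mathbf x$ lies in the localizing subcategory generated by the projectives, so it is perfect. Thus $H^*(V/\!/\mathbf x)$ is finite-dimensional for compact $V$. Removing the $x_i$ one at a time, the graded Nakayama lemma shows that $H^*(V)$ is finite over $R$. In particular $H$ is finitely generated.

Finally, if $\mathfrak q\subset H$ lies over $\mathfrak p$, then $0\ne\Gamma_{\mathfrak q}\mathcal T\subset\Gamma_{\mathfrak p}\mathcal T$. So these categories are equal. ∎

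**Remark 2.2.** Condition $(*)$ holds whenever $\mathbf 1/\!/\boldsymbol\delta\in\langle\Delta\rangle$. Indeed, $m^*N=0$ gives $N\otimes\Delta=0$, hence $N/\!/\boldsymbol\delta=0$, and nilpotence forces $N=0$.

If cohomology is finitely generated and $R=H$, then $\operatorname{supp}(\mathbf 1/\!/\boldsymbol\delta)\subset\operatorname{supp}\Delta$, because $H^*(\Delta)=H^*(\mathbf 1)$ with $H\otimes H$ acting through multiplication.

## 3. Cohomology classes from a central deformation

Let $\mathcal B$ be a finite tensor category and $L$ an augmented algebra in $\operatorname{Ind}\mathcal B$. Call the right $L$-modules $V\otimes L$, for $V\in\operatorname{Ind}\mathcal B$, *free*. Let $(Z,\mathfrak m)$ be a regular local $k$-algebra of dimension $n$ with residue field $k$. Suppose that $Z\otimes\mathbf 1\to L$ is a central algebra map making $L$ flat over $Z$. Put $\bar L=L/\mathfrak mL$.

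**Lemma 3.1.** *Suppose that $\mathbf 1$ lies in the thick subcategory of $D^b(L)$ generated by free modules. Then there are classes $\zeta_1,\dots,\zeta_n\in\operatorname{Ext}^2_{\bar L}(\mathbf 1,\mathbf 1)$ such that:*

*(a) each $\zeta_i$ maps to zero in $\operatorname{Ext}^2_{\mathcal B}(\mathbf 1,\mathbf 1)$;*

*(b) if a graded cohomological functor $h$ on $D^b(\bar L)$ vanishes on free modules, and each $\zeta_i$ acts nilpotently on $h(\mathbf 1)$, then $h(\mathbf 1)=0$.*

*Proof.* Let $\mathsf K$ be the Koszul dg algebra on a regular system of parameters of $Z$. Put $E=L\otimes_Z\mathsf K$ and $\Lambda=k\otimes_Z\mathsf K$. Then $\Lambda$ is an exterior algebra on $n$ generators of degree $-1$, and we have maps of dg algebras
$$\bar L\xleftarrow{\ \simeq\ }E\longrightarrow\Lambda\otimes\mathbf 1.\tag{3.1}$$
The first is a quasi-isomorphism by flatness, so it induces an equivalence of derived categories. Restriction of scalars therefore gives an exact functor $\Theta$ from the thick subcategory of $D(\Lambda)$ generated by $k$ to $D^b(\bar L)$, with $\Theta(k)=\mathbf 1$.

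The functor $-\otimes_Z\mathsf K$ from $D^b(L)$ to $D(E)\simeq D(\bar L)$ sends $V\otimes L$ to $V\otimes\bar L$, and $\mathbf 1$ to $\Theta(\Lambda)$. So $\Theta(\Lambda)$ lies in the thick subcategory generated by free $\bar L$-modules.

The algebra $\operatorname{Ext}^*_\Lambda(k,k)=k[\chi_1,\dots,\chi_n]$, with $|\chi_i|=2$, acts centrally on $D(\Lambda)$. By Koszul duality, $k/\!/\boldsymbol\chi$ is a shift of $\Lambda$. Set $\zeta_i=\Theta(\chi_i)$. The composite of $\Theta$ with the forgetful functor factors through $D^b(k)$, which gives (a).

For (b), put $h_i=h\Theta(k/\!/(\chi_1,\dots,\chi_i))$. Then $h_n=0$. Each $\chi_j$ acts nilpotently on $h_0=h(\mathbf 1)$, hence on every $h_i$. If $h_i=0$, then $\chi_i$ also acts bijectively on $h_{i-1}$, so $h_{i-1}=0$. Thus $h_0=0$. ∎

## 4. Proof of Theorem C

In this section $G$ is simply connected, and the field and the quantum parameter are arbitrary.

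### Notation and known facts

Let $J$ be $G$, the positive Borel $B$, or the minimal parabolic $P_s$ attached to a simple reflection $s$. The integrable weight modules for the corresponding divided power algebra are the right comodules over a Hopf algebra $\mathcal O(J)$. We call them $J$-modules and write $\mathcal O=\mathcal O(G)$.

Let $\alpha_s$ and $\omega_s$ be the simple roots and fundamental weights, and put $n_s(\lambda)=\langle\lambda,\alpha_s^\vee\rangle$. Let $k(\lambda)$ be the $B$-character of weight $-\lambda$, and put $M(\lambda)=k(\lambda)\otimes M$. For dominant $\lambda$, let $V(\lambda)$ be the Weyl module and $V_w(\lambda)$ its Demazure submodules.

Derived induction commutes with filtered colimits and satisfies the tensor identity on both sides. We also use the following facts.

- **(F1)** $R^i\operatorname{Ind}_B^{P_s}=0$ for $i>1$. If $n=n_s(\lambda)\ge-1$, then $R\operatorname{Ind}_B^{P_s}k(\lambda)$ lies in degree zero, with $B$-composition factors $k(\lambda-j\alpha_s)$ for $0\le j\le n$ [APW, §4].
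- **(F2)** For dominant $\lambda$, $R\operatorname{Ind}_B^Gk(\lambda)=V(\lambda)^*$. This is quantum Kempf vanishing [RH, Wo].
- **(F3)** If $sw>w$, restriction of linear forms induces $V_{sw}(\lambda)^*\cong R\operatorname{Ind}_B^{P_s}V_w(\lambda)^*$ [RH, §5].

Fact (F3) follows from the rank one theory and Kashiwara's string filtration. That filtration is defined over $\mathbb Z[v^{\pm1}]$ [RH, §3], so it applies at every specialization.

### Two module categories

Let $\mathcal Y_J$ be the category of right $\mathcal O$-modules with a right $\mathcal O(J)$-coaction $\rho$ such that
$$\rho(ma)=m_{(0)}a_{(2)}\otimes S(a_{(1)})m_{(1)}a_{(3)}.$$
Thus $\mathcal Y_G$ is the category of Yetter–Drinfeld modules. The forgetful functor to $J$-modules has an exact left adjoint $W\mapsto W\#\mathcal O$, whose underlying $\mathcal O$-module is $W\otimes\mathcal O$. These are the *free* objects. We allow $W$ to be infinite-dimensional.

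Let $\mathcal H_J$ be the category of right modules over the algebra $\mathcal O$ in the tensor category of $(\mathcal O(B),\mathcal O(J))$-bicomodules. Its free objects are $W\otimes\mathcal O$, for bicomodules $W$. The coaction $m\mapsto m_{(0)}\otimes S(m_{(-1)})m_{(1)}$ defines an exact functor $\mathcal H_B\to\mathcal Y_B$ that takes free objects to free objects.

For both $\mathcal Y$ and $\mathcal H$, restriction from $J$ to $B$ commutes with the free functors. So its right adjoint is ordinary induction on underlying right comodules. The same holds for derived induction, because the forgetful functors preserve injectives. (For $\mathcal H$, also use that an injective bicomodule is injective as a right comodule.) Isomorphisms can therefore be tested on underlying right comodules.

Put $D_s=\operatorname{Res}R\operatorname{Ind}_B^{P_s}$, with counit $\epsilon_s:D_s\to\mathrm{id}$. By (F1), $\epsilon_s$ is invertible on objects restricted from $P_s$, and $D_s\epsilon_s$ is invertible. For a reduced word $\underline w=s_1\cdots s_l$, put $D_{\underline w}=D_{s_1}\cdots D_{s_l}$. There is a natural map
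$$c_{\underline w}:\ \operatorname{Res}R\operatorname{Ind}_B^GM\cong D_{\underline w}\operatorname{Res}R\operatorname{Ind}_B^GM\longrightarrow D_{\underline w}M.$$

**Lemma 4.1.** *Let $M$ be a bounded complex of $B$-modules. If $sw<w$, then $\epsilon_s$ is invertible on $D_{\underline w}M$. If $w=w_0$ is the longest element, then $c_{\underline w}$ is invertible.*

*Proof.* For $M=k(\lambda)$ with $\lambda$ dominant, (F2) and (F3) identify $c_{\underline w}$ with the restriction $V(\lambda)^*\to V_w(\lambda)^*$. Both assertions follow in this case.

The complexes satisfying the lemma form a triangulated subcategory, stable under tensoring with $G$-modules and under filtered unions of modules. It therefore suffices to show that this subcategory contains all characters.

Let $\Omega$ be the finite set of Weyl conjugates of the dominant weights with all $n_s\le1$. We claim that the characters in $\Omega$ generate all characters under triangles and tensoring with $G$-modules.

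Let $\mu=y\mu^+\notin\Omega$, with $y$ in the Weyl group and $\mu^+$ dominant. Choose $s$ with $n_s(\mu^+)\ge2$, and put $\lambda=\mu^+-\omega_s$. Every weight $\nu\ne\omega_s$ of $V(\omega_s)$ satisfies $\nu\le\omega_s-\alpha_s$ and $|\nu|\le|\omega_s|$. Since $\lambda$ is dominant and $n_s(\lambda)>0$, this gives $|\lambda+\nu|<|\mu|$. So $V(\omega_s)^*\otimes k(y\lambda)$ has $k(\mu)$ as a composition factor once, and all its other factors have smaller norm. Induction on the norm proves the claim.

Twisting by a character shows that every translate of $\Omega$ also generates. Some translate consists of dominant weights. ∎

In particular, $R\operatorname{Ind}_B^G$ preserves bounded complexes.

**Lemma 4.2.** *For $M\in D^b(\mathcal H_B)$, the cone of $\epsilon_s:D_sM\to M$ is isomorphic to $\big(D_s(M(\omega_s-\alpha_s))\big)(-\omega_s)[1]$.*

*Proof.* Write $\omega=\omega_s$ and $\alpha=\alpha_s$. By (F1) there is a $P_s$-module $V$ with an exact sequence
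$$0\to k(\omega-\alpha)\to V\to k(\omega)\to0.\tag{4.1}$$
The tensor identity and (F1) also give
$$D_s\big((D_sN)(\lambda)\big)=0\quad\text{whenever }n_s(\lambda)=-1.\tag{4.2}$$

Suppose that a bounded complex $N$ has $D_sN=D_s(N(-\omega))=0$. By (4.1) and induction on $n_s(\lambda)$ in both directions, $D_s(N(\lambda))=0$ for every $\lambda$. By adjunction, $R\operatorname{Hom}_B(k(\lambda),N)=0$ for every $\lambda$. The lowest nonzero cohomology module of $N$ would contain a character, so $N=0$.

Let $C$ be the cone in the statement. Then $D_sC=0$. By (4.2), the preceding paragraph applies to the cone of $\epsilon_s$ on $C(\omega)$, so that cone is zero. Using (4.1) and then (4.2), we obtain
$$C(\omega)\cong D_s(C(\omega))\cong D_s(C(\omega-\alpha))[1]\cong D_s(M(\omega-\alpha))[1].\qquad∎$$

**Proposition 4.3.** *The free objects generate $D^b(\mathcal H_B)$ as a thick subcategory.*

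*Proof.* Let $\mathcal F$ be the thick subcategory they generate. It is stable under twists by characters. It is stable under each $D_s$, because $D_s(W\otimes\mathcal O)\cong D_s(W)\otimes\mathcal O$. By the fundamental theorem of Hopf modules, every object of $\mathcal H_G$ is free. Hence Lemma 4.1 gives $D_{\underline w_0}M\in\mathcal F$ for every $M$.

We prove that $D_{\underline w}M\in\mathcal F$ for every reduced word, by descending induction on its length. Put
$$N=D_{\underline w}M,\qquad\omega=\sum_{s:\ sw>w}\omega_s.$$
We claim that for every $s$, the cone of $\epsilon_s$ on $N(\omega)$ lies in $\mathcal F$.

- If $sw<w$, then $n_s(\omega)=0$, so twisting by $\omega$ commutes with $D_s$. The cone is zero by Lemma 4.1.
- If $sw>w$, then $n_s(\omega+\omega_s-\alpha_s)=0$. By Lemma 4.2, the cone is a shifted twist of $D_sN=D_{s\underline w}M$. This lies in $\mathcal F$ by induction.

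Since $\mathcal F$ is stable under every $D_s$, the composite of counits $D_{\underline w_0}(N(\omega))\to N(\omega)$ has its cone in $\mathcal F$. Its source also lies in $\mathcal F$. Hence $N\in\mathcal F$. The empty word gives the proposition. ∎

**Lemma 4.4.** *Put $A=\mathcal O(B)$. In the bounded derived category of Yetter–Drinfeld modules over $A$, the trivial module lies in the thick subcategory generated by the free modules $W\#A$.*

*Proof.* The algebra $A$ is a skew Laurent extension of the graded dual of the positive divided power algebra. That dual is an iterated Ore extension of $k$, by the integral Levendorskii–Soibelman relations for the dual PBW basis [Ki, §4]. So $A$ is noetherian of finite global dimension.

Resolve $k$ by modules $W\#A$ with $W$ finite-dimensional. A high syzygy $M$ is finitely generated and projective over $A$. It suffices to treat every Yetter–Drinfeld module $M$ with these two properties.

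The weight decomposition makes $M$ a graded module for the adjoint grading of $A$. The degrees of $A$ are sums of negative roots, and $A_0=k[\mathsf P]$ is spanned by grouplike elements. Thus, as a graded module, $M\cong\bar M\otimes_{A_0}A$ for a finitely generated graded projective $A_0$-module $\bar M$.

Let $\lambda$ be a weight of $M$ of maximal height. Then $M_\lambda$ is a projective $A_0$-module. It is also a $B$-submodule, on which $B$ acts by the character of weight $\lambda$. Hence $M_\lambda A\cong M_\lambda\otimes_{A_0}A$ is a Yetter–Drinfeld submodule.

Choose an $A_0$-linear section of $M_\lambda\otimes_kA_0\to M_\lambda$. It extends to an $A$-linear section of $M_\lambda\#A\to M_\lambda A$. This section is colinear on the generators $M_\lambda$, hence everywhere. So $M_\lambda A$ is a summand of a free Yetter–Drinfeld module.

The quotient $M/M_\lambda A$ is again projective over $A$, and its $\bar M$ has fewer weights. Induction finishes the proof. ∎

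*Proof of Theorem C.* Apply Proposition 4.3 to $W\otimes\mathcal O(B)\in\mathcal H_B$, and pass to $\mathcal Y_B$. This shows that $W\#\mathcal O(B)$ lies in the thick subcategory of $D^b(\mathcal Y_B)$ generated by the objects $W'\#\mathcal O$. By Lemma 4.4, so does $k$.

Now apply $R\operatorname{Ind}_B^G$. It sends $k$ to $k$, by (F2). It remains to check that the natural map
$$(R\operatorname{Ind}_B^GW)\#\mathcal O\longrightarrow R\operatorname{Ind}_B^G(W\#\mathcal O)$$
is invertible. On underlying comodules, this map is defined with $\mathcal O$ replaced by any $\mathcal O$-bicomodule. Both sides are exact in that bicomodule and commute with filtered unions. For a simple bicomodule, the construction has the form $W\mapsto V'\otimes W\otimes V$ with $G$-modules $V,V'$. In that case the map is the two-sided tensor identity. ∎

## 5. Theorem A for simply connected groups

Let $G$ be simply connected, $\mathcal U=\operatorname{rep}G_q$ and $\mathcal C=\mathcal C(G,q)$. Let $\Phi:\mathcal U\to\mathcal C$ be the braided de-equivariantization functor. By [N1], $\mathcal U\simeq\mathcal C^{\check G}$. By [N2], $\mathcal U$ has enough projectives.

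Consider the coend Hopf algebras
$$\mathcal L_{\mathcal U}=\int^{V\in\mathcal U}V^*\otimes V,\qquad\mathcal L_{\mathcal C}=\int^{X\in\mathcal C}X^*\otimes X.$$
Modules over the coend of a braided category form its Drinfeld center, compatibly with the forgetful functor and the unit object; see [BV]. Thus $\mathcal L_{\mathcal U}$-modules in $\operatorname{Ind}\mathcal U$ form $\mathcal Y_G$, and $\mathcal L_{\mathcal C}$-modules in $\operatorname{Ind}\mathcal C$ form $\operatorname{Ind}\mathcal Z(\mathcal C)$.

**Lemma 5.1.** *The algebra $\Phi(\mathcal L_{\mathcal U})$ is flat over the central subalgebra $\mathcal O(\check G)\otimes\mathbf 1$. Its fiber at the identity of $\check G$ is $\mathcal L_{\mathcal C}$.*

*Proof.* The coend of $\mathcal E$ maps centrally to $\mathcal L_{\mathcal U}$, because $\mathcal E$ lies in the Müger center. The functor $\Phi$ takes it to $\mathcal O(\check G)\otimes\mathbf 1$. Since $\Phi$ is braided, the canonical map $\Phi(\mathcal L_{\mathcal U})\to\mathcal L_{\mathcal C}$ is a map of augmented algebras.

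The right adjoint of $\Phi$ is exact and faithful. So we can choose a projective $T\in\mathcal U$ such that $\Phi T$ is a projective generator of $\mathcal C$. Then $A=\operatorname{End}(\Phi T)$ is a finite-dimensional $\check G$-algebra. This identifies $\mathcal C$ with $A$-modules, $\mathcal U$ with $\check G$-equivariant $A$-modules, and $\Phi$ with the forgetful functor. The category $\mathcal E$ acts by the usual tensor product.

Identify $\mathcal C\boxtimes\mathcal C$ with $A$-bimodules through $X^*\boxtimes Y\mapsto\operatorname{Hom}_k(X,Y)$. The two coends become coalgebras of matrix coefficients:
$$\int^{V\in\mathcal U}(\Phi V)^*\boxtimes\Phi V=A^*\otimes\mathcal O(\check G),\qquad\int^{X\in\mathcal C}X^*\boxtimes X=A^*.$$
Here $\mathcal O(\check G)$ acts by multiplication on the second factor, and the canonical map between the coends is evaluation at the identity. Applying the exact functor $m$ proves the lemma. ∎

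The braiding and its reverse define a tensor functor $\iota:\mathcal C\boxtimes\mathcal C\to\mathcal Z(\mathcal C)$ lifting $m$. It is an equivalence when $\mathcal C$ has trivial Müger center [Sh]. The next lemma covers the remaining parameters as well.

**Lemma 5.2.** *We have $\iota_*\mathbf 1=\mathbf 1\oplus C$ with $H^*(C)=0$. In particular, $\iota$ induces an isomorphism of cohomology rings.*

*Proof.* Put
$$\mathsf M=\{\lambda\in\mathsf P:\kappa(\lambda,\mathsf P)\subset\mathbb Z\},\qquad\mathsf M_0=\{\lambda\in\mathsf M:\kappa(\lambda,\lambda)\in2\mathbb Z\}.$$
Objects of the Müger center of $\mathcal U$ have weights in $\mathsf M$, and $\mathcal E$ consists of those with weights in $\mathsf M_0$ [N1]. The Müger center of $\mathcal C$ is the de-equivariantization of that of $\mathcal U$. Since $[\mathsf M:\mathsf M_0]\le2$, it is either trivial or has exactly one further simple object $f$. We may assume the latter. Then $f$ is invertible of order two, and comes from weights in $\mathsf M\setminus\mathsf M_0$.

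Let $\mathcal I\subset\mathcal Z(\mathcal C)$ consist of the subquotients of objects in the image of $\iota$. Its centralizer is the Müger center of $\mathcal C$. By the double centralizer theorem and dimension formula of [Sh, §4], $\mathcal I$ is the centralizer of $f$, and $\operatorname{FPdim}\mathcal I=(\operatorname{FPdim}\mathcal C)^2/2$. In particular $\mathcal I$ is a direct summand of $\mathcal Z(\mathcal C)$: it is the even part for the grading by monodromy with $f$.

By [EGNO, Theorem 6.1.16 and Lemma 6.2.4], the right adjoint of $\iota$ is exact and $\operatorname{FPdim}\iota_*\mathbf 1=2$. Since $\iota(f\boxtimes f)\cong\mathbf 1$, we get $\iota_*\mathbf 1=\mathbf 1\oplus(f\boxtimes f)$.

It remains to show that $H^*(f)=0$. Let $\lambda=\sum n_i\alpha_i\in\mathsf M\cap\mathsf Q$. The numbers $b_i=\kappa(\lambda,\omega_i)=n_i\kappa(\alpha_i,\alpha_i)/2$ are integers, so
$$\kappa(\lambda,\lambda)=2\sum_in_ib_i+2\sum_{i<j}b_in_j\langle\alpha_j,\alpha_i^\vee\rangle$$
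is even. Thus $\mathsf M\cap\mathsf Q\subset\mathsf M_0$. It follows that $f$ has nonzero degree in the grading of $\mathcal C$ by $\mathsf P/(\mathsf Q+\mathsf M_0)$. Hence $H^*(f)=0$. ∎

*Proof of Theorem A for simply connected $G$.* Let $L$ be the localization of $\Phi(\mathcal L_{\mathcal U})$ at the identity of $\check G$. By Theorem C and Lemma 5.1, Lemma 3.1 applies to $L$, with $\bar L=\mathcal L_{\mathcal C}$. It gives classes $\zeta_i\in\operatorname{Ext}^2_{\mathcal Z(\mathcal C)}(\mathbf 1,\mathbf 1)$.

In characteristic zero, $\operatorname{Ext}^1_{\mathcal C}(\mathbf 1,\mathbf 1)=0$ [EGNO, Theorem 4.4.1]. By Lemma 5.2 and the Künneth formula, $\zeta_i=\iota(x_i\otimes1+1\otimes x_i')$ for classes $x_i,x_i'\in H$ of degree two. Lemma 3.1(a) gives $x_i+x_i'=0$. So $\zeta_i=\iota(\delta(x_i))$.

We verify $(*)$ for the polynomial ring $R=k[x_1,\dots,x_n]$. Given $N$ as in $(*)$, put $h=\operatorname{Hom}^*(-,\iota^*N)$. By adjunction,
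$$h(V\otimes\mathcal L_{\mathcal C})=\operatorname{Hom}^*(V,m^*N)=0.$$
The $\zeta_i$ act nilpotently on $\iota^*N$, so Lemma 3.1(b) gives $h(\mathbf 1)=0$. But $h(\mathbf 1)=H^*(N\otimes\iota_*\mathbf 1)$ contains $H^*(N)$ as a summand.

The same argument applies to $N\otimes C$ for every compact $C$. Hence $N=0$, and Proposition 2.1 shows that $\mathcal C$ is stratified. ∎

## 6. Theorem A for all semisimple groups

**Lemma 6.1.** *A braided finite tensor category graded by a finite group is stratified if and only if its trivial component is.*

*Proof.* The two categories have the same cohomology ring, and $H^*(V)$ depends only on the trivial component of $V$.

If $M\in\Gamma_{\mathfrak p}\mathcal T$ is nonzero, then $M\otimes V$ has nonzero trivial component for some compact $V$. This proves "if". Conversely, suppose that $M$ has trivial degree and $\Gamma_{\mathfrak p}\mathbf 1\in\langle M\rangle$. Projecting to the trivial component gives the same containment there. ∎

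**Lemma 6.2.** *Let a finite group $\Sigma$ act by braided autoequivalences on a braided finite tensor category $\mathcal B$ over $\mathbb C$. Suppose that $\mathcal B^\Sigma$ is stratified. Then $\mathcal B$ has finitely generated cohomology, and $\Gamma_{\mathfrak q}\mathbf 1\in\langle V\rangle$ for every compact $V$ and every $\mathfrak q\in\operatorname{supp}V$.*

*Proof.* Let $f:\mathcal B^\Sigma\to\mathcal B$ be the forgetful functor. Finite generation follows from $H^*(V)=H^*(f_*V)$.

Let $\Sigma'$ be the stabilizer of $\mathfrak q$, and let $\mathfrak p$ be the prime below $\mathfrak q$. For nonzero $N\in\Gamma_{\mathfrak q}\mathcal T(\mathcal B)$, the object $f_*N$ generates $\Gamma_{\mathfrak p}\mathbf 1$. Apply $\Gamma_{\mathfrak q}f^*$ and use $f^*f_*=\bigoplus_\sigma\sigma$. This gives
$$\Gamma_{\mathfrak q}\mathbf 1\in\Big\langle\bigoplus_{\sigma\in\Sigma'}\sigma N\Big\rangle.\tag{6.1}$$

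Choose a maximal subset $I\subset\Sigma'$ containing $1$ such that $E=\bigotimes_{\sigma\in I}\sigma V$ has $\Gamma_{\mathfrak q}E\ne0$. If $\tau I=I$, then $\tau E\cong E$. Let $E'$ be the sum of the $\tau E$ with $\tau\in\Sigma'$ and $\tau I\ne I$. By maximality, $\Gamma_{\mathfrak q}(E\otimes E')=0$.

Since $E$ and $E'$ are rigid, the ideals $\langle\Gamma_{\mathfrak q}E\rangle$ and $\langle\Gamma_{\mathfrak q}E'\rangle$ are mutually orthogonal. By (6.1), $\Gamma_{\mathfrak q}\mathbf 1=e\oplus e'$ with $e$ in the first ideal and $e'$ in the second. Moreover $e\ne0$, because $e\otimes E=\Gamma_{\mathfrak q}E$.

Finally, $\operatorname{End}^*(\Gamma_{\mathfrak q}\mathbf 1)$ is the cohomology of the derived $\mathfrak q$-completion of $\mathbf 1_{\mathfrak q}$. Since $H^*(\mathbf 1)$ is noetherian, this is the graded $\mathfrak q$-adic completion of $H^*(\mathbf 1)_{\mathfrak q}$, which has no nontrivial idempotents. So $e'=0$, and $\Gamma_{\mathfrak q}\mathbf 1\in\langle E\rangle\subset\langle V\rangle$. ∎

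*Proof of Theorem A.* The category $\operatorname{rep}G_q$ is graded by $\mathsf X/\mathsf Q$, and its trivial component $\mathcal U_0$ does not depend on the isogeny type. The induced grading of $\mathcal C(G,q)$ has trivial component
$$\mathcal C_0(G)=\operatorname{Vec}\otimes_{\mathcal E\cap\,\mathcal U_0}\mathcal U_0.$$

Let $\tilde G$ be the simply connected cover, with Tannakian center $\tilde{\mathcal E}$. Then $\tilde{\mathcal E}\cap\mathcal U_0\subset\mathcal E\cap\mathcal U_0$. These are the representation categories of isogenous groups, both central quotients of Lusztig's dual group [N1]. Hence $\mathcal C_0(\tilde G)=\mathcal C_0(G)^\Sigma$ for a finite group $\Sigma$.

By §5 and Lemma 6.1, the category $\mathcal C_0(\tilde G\times\tilde G)=\mathcal C_0(\tilde G)\boxtimes\mathcal C_0(\tilde G)$ is stratified. Apply Lemma 6.2 to $\mathcal B=\mathcal C_0(G)\boxtimes\mathcal C_0(G)$ and $V=\Delta$. By the support containment in Remark 2.2, we get $\mathbf 1/\!/\boldsymbol\delta\in\langle\Delta\rangle$. Thus $\mathcal C_0(G)$ satisfies $(*)$. Proposition 2.1 and Lemma 6.1 finish the proof. ∎

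## 7. Proof of Theorem B

Put $G=\mathbb G_{(r)}$. Modules over $D(G)$ form the braided category $\mathcal C=\operatorname{Coh}(G)^G$ of conjugation-equivariant sheaves under convolution.

Let $L$ and $Z$ be the local rings at the identity of $\mathbb G$ and of its Frobenius twist $\mathbb G^{(r)}$. Then $L$ is an algebra in $\operatorname{Ind}(\operatorname{rep}G)$, it is flat over the $G$-invariant subalgebra $Z$, and $\bar L=\mathcal O(G)$.

The hypothesis of Lemma 3.1 holds. For simply connected $\mathbb G$, take Theorem C at $q=1$, restrict to $G$ and localize. A quasi-logarithm instead gives an equivariant regular system of parameters $\mathfrak g^*\to L$, hence the finite free resolution $\bigwedge^\bullet\mathfrak g^*\otimes L$ of $k$.

Let $x_1,\dots,x_n\in H$ be the classes supplied by Lemma 3.1. Put $R=H^{2*}(G,k)[x_1,\dots,x_n]$, and let $N$ be as in $(*)$. The functor $m$ factors as
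$$\operatorname{Coh}(G\times G)^{G\times G}\xrightarrow{\ \operatorname{res}\ }\operatorname{Coh}(G\times G)^G\xrightarrow{\ \mu_*\ }\operatorname{Coh}(G)^G,$$
where $\mu$ is multiplication. In this section, stars on maps of schemes denote pushforward and pullback of sheaves. Put $N'=\operatorname{res}N$, so that $\mu_*N'=0$.

Define maps $\mathbb G\to\mathbb G\times\mathbb G$ by $i_1(g)=(g,1)$, $i_2(g)=(1,g)$ and $j(g)=(g,g^{-1})$. Each such map $\phi$ is pointed and $G$-equivariant, and commutes with Frobenius. Write the pullbacks of parameters of $(\mathbb G\times\mathbb G)^{(r)}$ as $Z$-linear combinations of parameters of $Z$. This extends $\phi$ to a map between the diagrams (3.1) for the two groups. On the exterior algebras it is the transpose of the differential $d\phi^{(r)}$ at the identity. Therefore $\phi_*x_a$ depends linearly on $d\phi^{(r)}$, and
$$j_*x_a=i_{1*}x_a-i_{2*}x_a=\operatorname{res}\delta(x_a).$$

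The map $j$ identifies $G$ with $\mu^{-1}(1)$. So $j_*(V\otimes\mathcal O(G))=\mu^*V$ for every $G$-module $V$, viewed as a sheaf at the identity. By adjunction, $h=\operatorname{Hom}^*(j_*(-),N')$ vanishes on free modules. By the displayed formula, the $x_a$ act nilpotently on $h(\mathbf 1)$. Lemma 3.1(b) gives $H^*(N')=0$.

The same applies to $N'\otimes V$ for every $V\in\operatorname{rep}G$. Since $G$ is infinitesimal, every simple object of $\operatorname{Coh}(G\times G)^G$ comes from $\operatorname{rep}G$. Hence $N'=0$.

By the projection formula, $N\otimes\Delta_G=0$, where $\Delta_G=\operatorname{Ind}_G^{G\times G}k$. Let $\mathbf y$ generate $H^{2*}(G,k)$. Support classifies thick ideals for the finite group scheme $G\times G$ [FP; BIKP, Theorem 10.3]. By Remark 2.2, $\mathbf 1/\!/\delta(\mathbf y)$ therefore lies in the thick ideal generated by $\Delta_G$. So $N/\!/\delta(\mathbf y)=0$, and nilpotence gives $N=0$.

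This proves $(*)$, and Proposition 2.1 applies. ∎
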